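\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\detz}{\operatorname{det}_{\zeta}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Dd}{\mathcal D}

\begin{document}

\title[An Upper Bound for the $\zeta$-determinant]
{An Upper Bound for the $\zeta$-determinant of the Laplacian on Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\zeta$-determinant of the Laplacian on a closed,
connected Riemannian three-manifold of volume one is bounded from above
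by an absolute constant. No assumption is made on the curvature, the
conformal class or the topology. The bound decays exponentially with the
negative part of the Yamabe constant, and hence with the hyperbolic
volume. The main step is a sharp lower bound for the regular part of the
Green function of $\Delta+a$ in terms of a lower bound for the scalar
curvature, which we prove with spinors. The Appendix contains the
pointwise inequality on which this step rests.
\end{abstract}

\maketitle

\section*{Results}

Let $\Delta=\Delta_g=-\dv\nabla$ be the Laplacian acting on functions on
a closed, connected Riemannian manifold $(M,g)$ of dimension three. For a
smooth real potential $V$ with $L=\Delta+V\ge0$ we put, following
\cite{RS},
\[
\zeta_L(s)=\sum_{\lambda>0}\lambda^{-s}\,,\qquad
\detz L=e^{-\zeta_L'(0)}\,,
\]
where $\lambda$ runs over the eigenvalues of $L$. Since
$\zeta_\Delta(0)=-1$, the ratio
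\begin{equation}\label{e:ratio}
\frac{\detz\Delta_g}{\Vol(M,g)^{2/3}}
\end{equation}
does not change when $g$ is multiplied by a constant. The problem
considered in this paper is whether \eqref{e:ratio} is bounded from above
on the space of all metrics.

The corresponding problem for surfaces has a classical solution. Osgood,
Phillips and Sarnak \cite{OPS} showed that constant curvature maximizes
the determinant among conformal metrics of given area. Together with the
behavior of the determinant at the boundary of moduli space (see
\cite{Wo}), this gives an upper bound in each genus. For the conformal
Laplacian on four-manifolds, estimates within a conformal class were
obtained in \cite{BCY}. These works rest on a Polyakov formula, that is,
on a local expression for the conformal variation of the determinant.

In dimension three the variation of \eqref{e:ratio} is not local, even in
conformal directions. Richardson \cite{Ri} proved that the round
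three-sphere is a local maximum in its conformal class. Okikiolu
\cite{Ok} proved that it is a local maximum among all metrics. She also
showed that in dimension three there are no local minima, and that every
critical point of $-\detz\Delta$ has finite index. Global extrema are
known in finite-dimensional families of flat metrics (see \cite{SS},
\cite{FR}). These results lead to the problem of maximizing
\eqref{e:ratio}. However, to our knowledge it was not known for any
three-manifold, the sphere included, whether the supremum is finite.

We show that it is finite, with a bound that does not depend on the
manifold. Let $R$ denote the scalar curvature and let
\[
Y=Y(M,g)=\inf_{\hat g\in[g]}\ \Vol(M,\hat g)^{-1/3}\int_M R_{\hat g}\,
dv_{\hat g}
\]
be the Yamabe constant. We write $Y_-=\max(-Y,0)$.

\begin{thm}\label{t:main}
There is an absolute constant $C$ such that every closed, connected
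Riemannian three-manifold satisfies
\begin{equation}\label{e:main}
\detz\Delta_g\ \le\ C\cdot\Vol(M,g)^{2/3}\cdot
\exp\Bigl(-\frac1{24\pi}\Bigl(\frac{Y_-}{6}\Bigr)^{3/2}\Bigr)\,.
\end{equation}
If $Y\le0$, then \eqref{e:main} holds with $C=106$.
\end{thm}

If an orientable $M$ carries a metric $g_0$ of curvature $-1$, then
$Y(M,g)\le-6\Vol(M,g_0)^{2/3}$ for every $g$. This is a consequence of
the work of Perelman (see \cite{An}, \cite{KL}). Hence we have the
following Corollary.

\begin{cor}\label{c:hyp}
Let $(M,g_0)$ be a closed, connected, orientable hyperbolic
three-manifold. Every metric $g$ of volume one on $M$ satisfies
\[
\detz\Delta_g\le 106\cdot e^{-\Vol(M,g_0)/24\pi}\,.
\]
\end{cor}

The same argument gives a bound for invertible operators, in which the
volume does not appear.

\begin{thm}\label{t:schr}
There is an absolute constant $C'$ such that, on every closed, connected
Riemannian three-manifold and for every smooth $V$ with $\Delta_g+V>0$,
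\begin{equation}\label{e:schr}
\detz(\Delta_g+V)\ \le\ C'\cdot
\exp\Bigl(-\frac1{24\pi}\Bigl(\frac{Y_-}{6}\Bigr)^{3/2}\Bigr)\,.
\end{equation}
If $Y\le0$, then \eqref{e:schr} holds with $C'=1$.
\end{thm}

Let us describe the proof. A conformal change makes the scalar curvature
constant, at the cost of a potential about which we know nothing. We then
increase the potential to infinity. In the limit the determinant is
controlled by the first two heat coefficients, and what remains is to
estimate its variation along the way. Let $G_V(x,y)$ be the kernel of
$(\Delta+V)^{-1}$. The variation is given by the \emph{mass}
\begin{equation}\label{e:mass}
\rho_V(x)=\lim_{y\to x}\Bigl(G_V(x,y)-\frac1{4\pi\,d(x,y)}\Bigr)\,.
\end{equation}
We write $G_a$ and $\rho_a$ when the potential is a constant $a>0$. There
are three difficulties.

The first is that the mass is a global quantity, while the scalar
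curvature is all that we control. This is dealt with by the following
comparison theorem.

\begin{thm}\label{t:mass}
There is an absolute constant $K\ge\frac14$ with the following property.
Let $(M,g)$ be a closed, connected Riemannian three-manifold with
$R\ge R_0$ for a constant $R_0$, and put
\begin{equation}\label{e:m}
m(a)=\frac{\sqrt a}{4\pi}-\frac{R_0}{48\pi\sqrt a}\,.
\end{equation}
Then, for every $x\in M$ and every $a>0$ with $a\ge KR_0$,
\begin{align}
\rho_a(x)+m(a)&\ge0\,,\label{e:mass1}\\
\rho_a(x)+m(a)+a\int_M G_a(x,y)^2\,dy&\ge a\,m'(a)\,.\label{e:mass2}
\end{align}
\end{thm}

For $R_0\le0$ there is no restriction on $a>0$. In particular, $R\ge0$
implies that the mass of $\Delta+a$ is everywhere at least its Euclidean
value $-\sqrt a/4\pi$. If $R=R_0$, then $-m(a)$ is the sum of the first
two terms in the expansion of $\rho_a$ for large $a$, so both
coefficients in \eqref{e:m} are sharp.

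The second difficulty is that Theorem \ref{t:mass} concerns constant
potentials only. We increase the potential in the direction of the
equilibrium density of the kernel $G_a(x,y)^2$. In this direction the
variation has a lower bound which involves $V$ only through its integral.

The third is the zero eigenvalue of $\Delta_g$. We remove it by a
perturbation of rank one. The resulting error is absorbed by the excess
in \eqref{e:mass1}, so that no Sobolev inequality is needed.

In Section 1 we derive Theorems \ref{t:main} and \ref{t:schr} from
Theorem \ref{t:mass}. In Section 2 we prove Theorem \ref{t:mass}. That
proof uses an elementary inequality for the divergence of an explicit
vector field (Proposition \ref{p:div}), which is verified in the
Appendix.

\begin{rem}\label{r:sharp}
We do not determine the best constants. On the round sphere the ratio
\eqref{e:ratio} equals $0.457\dots$, and we leave open whether this is
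the global maximum. The exponential order in Corollary \ref{c:hyp} is the
correct one. Indeed, along a sequence of hyperbolic manifolds with a
uniform spectral gap and with injectivity radius tending to infinity,
$\ln\detz\Delta/\Vol$ tends to the value $-1/6\pi$ given by the heat
kernel of hyperbolic space.
\end{rem}

\begin{rem}\label{r:rel}
Theorem \ref{t:mass} is a relative of the positive mass theorem. The use
of spinors goes back to Witten \cite{Wi}. Ammann and Humbert \cite{AH}
carried out his argument on a closed manifold with the Green function of
the Dirac operator, and the norm of that Green function serves as a test
function in \cite{HH}. Both arguments concern the mass of the conformal
Laplacian. The idea of using a Green function as a substitute for the
distance, under a lower bound for the scalar curvature, is taken from
\cite{MW} and \cite{AMO}. The fact that pointwise powers of Green kernels
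obey a maximum principle is known in potential theory (see \cite{DD} and
the references given there). We prove the case we need in Lemma
\ref{l:nu}.
\end{rem}

\section{The Variation Formula. Reduction to the Green Function}

All integrals without a specified domain are taken over $M$, and
potentials are smooth and real. We begin with some standard facts.
Hadamard's construction (see \cite[\S17.4]{Ho}) shows that near the
diagonal
\begin{equation}\label{e:had}
G_V(x,y)=\frac{H(x,y)}{4\pi\,d(x,y)}+B(x,y)\,,\qquad H=1+O(d^2)\,,
\end{equation}
where $H$ and $B$ are smooth and depend smoothly on parameters. The same
is true for a positive operator $\nabla^*\nabla+V$ on a vector bundle,
with $1$ replaced by parallel transport. Thus $\rho_V(x)=B(x,x)$ is
smooth, and $x\mapsto G_V(x,\cdot)$ is continuous with values in $L^2$.

\begin{prop}\label{p:std}
Let $L=\Delta_g+V>0$.

{\rm(a)} For smooth $f$ we have
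$\frac d{d\mu}\ln\detz(L+\mu f)\big|_{\mu=0}=\int f\rho_V$.

{\rm(b)} For smooth $w>0$, the operator $w^{-5}Lw$ is a positive operator
of the form $\Delta_{w^4g}+V'$, and it has the same determinant as $L$.

{\rm(c)} As $a\to\infty$ we have, uniformly in $x$,
\begin{gather*}
\rho_a(x)=-\frac{\sqrt a}{4\pi}+\frac{R(x)}{48\pi\sqrt a}+O(a^{-3/2})\,,\\
\int G_a(x,y)^2dy=\frac1{8\pi\sqrt a}+O(a^{-3/2})\,,\\
\ln\detz(\Delta+a)=\int\Bigl(-\frac{a^{3/2}}{6\pi}
+\frac{R\sqrt a}{24\pi}\Bigr)+O(a^{-1/2})\,.
\end{gather*}
\end{prop}

\begin{proof}
The kernel $\Ee(t;x,y)$ of $e^{-tL}$ has an expansion
\[
\Ee(t;x,x)\sim(4\pi t)^{-3/2}\bigl(1+t(R/6-V)+\dots\bigr)
\]
which contains only half-integer powers of $t$ (see \cite{Gi}), and
\[
\rho_V(x)=\int_0^\infty\bigl(\Ee(t;x,x)-(4\pi t)^{-3/2}\bigr)dt\,.
\]
By Duhamel's formula, the variation of $\zeta_L(s)$ in (a) is
$-\Gamma(s)^{-1}\int_0^\infty t^s\Tr(fe^{-tL})dt$. The continuation of
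the integral to $s=0$ equals $\int f\rho_V$, which proves (a).

The first claim in (b) is the conformal covariance of $\Delta+R/8$. For
the second we argue as in \cite{PR}. Along $L_\mu=w^{-5\mu}Lw^{\mu}$ the
variation of the $\zeta$-function is $4s\Tr(\ln w\cdot L_\mu^{-s})$. The
trace vanishes at $s=0$, because the heat expansion has no constant term.

To obtain (c), insert the heat expansion of $\Delta$, multiplied by
$e^{-at}$, in the formula for the mass, in
$\int G_a(x,y)^2dy=\int_0^\infty t\,\Ee(t;x,x)dt$, and in the Mellin
transform defining the $\zeta$-function.
\end{proof}

From here through Proposition \ref{p:key} we assume that \emph{the scalar
curvature $R$ is constant}, and we use Theorem \ref{t:mass} with $R_0=R$.
Put $a_0=-R/6$ if $R<0$ and $a_0=KR$ if $R>0$. If $R=0$, let $a_0$ be any
positive number. Since $m'(a)=(8\pi\sqrt a)^{-1}(1+R/12a)$, for
$a\ge a_0$ we have
\begin{equation}\label{e:mprime}
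m(a)\ge0\,,\qquad
\frac1{16\pi\sqrt a}\le m'(a)\le\frac1{6\pi\sqrt a}\,,\qquad
\delta_a:=\rho_a+m(a)\ge0\,.
\end{equation}

We fix a smooth function $\sigma\ge0$ with $\int\sigma^{6/5}\le1$ and put
$\Lambda=32\pi$. On the convex set of potentials with $\Delta+V>0$ we
define
\begin{equation}\label{e:F}
\Ff(V)=\ln\detz(\Delta+V)
+\ln\bigl(1+\Lambda^{-1}\langle\sigma,G_V\sigma\rangle\bigr)\,.
\end{equation}
This is the logarithm of the determinant of the rank one perturbation
$\tilde L=\Delta+V+\Lambda^{-1}\langle\sigma,\cdot\rangle\sigma$. The
kernel and the mass of $\tilde G=\tilde L^{-1}$ are
\[
\tilde G(x,y)=G_V(x,y)-\frac{\phi(x)\phi(y)}{\Lambda+\langle\sigma,\phi\rangle}\,,
\qquad
\tilde\rho_V=\rho_V-\frac{\phi^2}{\Lambda+\langle\sigma,\phi\rangle}\,,
\]
where $\phi=G_V\sigma$.

\begin{lem}\label{l:conc}
The functional $\Ff$ is concave, and its derivative in the direction $f$
is $\int f\tilde\rho_V$. For every $a>0$,
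\begin{equation}\label{e:tangent}
\tilde\rho_V(x)\ge\rho_a(x)-\int G_a(x,y)^2\bigl(V(y)-a\bigr)dy
-\Lambda^{-1}(G_a\sigma)(x)^2\,.
\end{equation}
\end{lem}

\begin{proof}
The formula for the derivative follows from Proposition \ref{p:std}(a),
since the derivative of $\langle\sigma,G_V\sigma\rangle$ is
$-\int f\phi^2$. The derivative of $\tilde G$ is $-\tilde Gf\tilde G$,
which has a continuous kernel. Hence the second derivative of $\Ff$ is
\[
-\iint\tilde G(x,y)^2f(x)f(y)\,dx\,dy
=-\|\tilde G^{1/2}f\tilde G^{1/2}\|_{HS}^2\le0\,.
\]
The operator $E=\tilde L-(\Delta+a)$ is bounded and self-adjoint, and
\[
\tilde G-G_a=-G_aEG_a+G_aE\tilde GEG_a\,.
\]
Both operators on the right have continuous kernels. The last one is a
nonnegative operator, so its kernel is nonnegative on the diagonal. This
gives \eqref{e:tangent}.
\end{proof}

Next we construct the direction in which the potential will be increased.

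\begin{lem}\label{l:nu}
For every $a>0$ there is a smooth function $\nu_a\ge0$, depending
continuously on $a$ in $C^\infty(M)$, such that
\begin{equation}\label{e:nu}
\int G_a(x,y)^2\nu_a(y)\,dy=1\qquad\text{for all }x\in M\,.
\end{equation}
Moreover, $\int\nu_a=O(\sqrt a)$ as $a\to\infty$.
\end{lem}

\begin{proof}
Let $T$ be the operator with kernel $G_a(x,y)^2$. By \eqref{e:had} it is
a self-adjoint classical pseudodifferential operator of order $-1$ with
principal symbol $(8|\xi|)^{-1}$, and it depends smoothly on $a$. For
smooth $f\ne0$ we have
$\langle f,Tf\rangle=\|G_a^{1/2}fG_a^{1/2}\|_{HS}^2>0$. By ellipticity,
$T:H^k\to H^{k+1}$ is an isomorphism for every $k$. We put
$\nu_a=T^{-1}1$.

To see that $\nu_a\ge0$, let $\eta>0$ and let $f$ minimize
$\langle f,(T+\eta)f\rangle-2\int f$ among the nonnegative functions in
$L^2$. The variational inequality says that $\eta f=\max(1-Tf,0)$. Thus
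$f$ is bounded and not zero, and $Tf$ is continuous. On the open set
$\{Tf>1\}$ the function $f$ vanishes, so $Tf$ is smooth there and
\[
\dv\nabla(Tf)(x)=2\int\bigl(|\nabla_xG_a(x,y)|^2+aG_a(x,y)^2\bigr)f(y)\,dy>0\,.
\]
Hence $Tf$ cannot attain its maximum in this set, and the set is empty.
It follows that $(T+\eta)f=1$, that is, $f=(T+\eta)^{-1}T\nu_a$. Since
$T$ is nonnegative and injective, $f\to\nu_a$ in $L^2$ as $\eta\to0$.
Therefore $\nu_a\ge0$.

The last assertion follows by integrating \eqref{e:nu} in $x$ and using
Proposition \ref{p:std}(c).
\end{proof}

The next Lemma controls the error produced by the rank one term.

\begin{lem}\label{l:err}
For every $a_1\ge a_0$,
\begin{equation}\label{e:err}
\int_{a_0}^{a_1}m'(a)\int\bigl(\Lambda^{-1}(G_a\sigma)^2-\delta_a\bigr)
\nu_a\ da\ \le\ \frac1{20}\,.
\end{equation}
\end{lem}

\begin{proof}
Fix $a\ge a_0$ and write $\sigma=\sigma_1+\sigma_2$, where $\sigma_1$ is
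equal to $\sigma$ on the set $\{\sigma>a^{5/4}\}$ and to zero elsewhere.
The Cauchy--Schwarz inequality gives
$(G_a\sigma_1)(x)^2\le\|\sigma_1\|_1\int G_a(x,y)^2\sigma_1(y)dy$. By
\eqref{e:nu},
\begin{equation}\label{e:s1}
\int(G_a\sigma_1)^2\nu_a\le\|\sigma_1\|_1^2\,.
\end{equation}

The function $h=G_a\sigma_2$ is of class $C^1$, and $0\le h\le a^{1/4}$
because $G_a1=1/a$. Fix $x$, and put $u=G_a(x,\cdot)$ and $k=h-h(x)$. The
function $uk^2$ is Lipschitz and vanishes at $x$. Testing the equation
for $u$ against it, we obtain
\[
\int u^2|\nabla k|^2=\int\bigl(|\nabla(uk)|^2+au^2k^2\bigr)\ge a\int u^2k^2\,.
\]
Since $h(x)^2\le2h^2+2k^2$, it follows that
\[
a\,h(x)^2\int G_a(x,y)^2dy\le2\int G_a(x,y)^2\bigl(|\nabla h|^2+ah^2\bigr)(y)\,dy\,.
\]
We multiply \eqref{e:mass2} by $h(x)^2\nu_a(x)$, integrate in $x$, and
use the last inequality together with \eqref{e:nu}. This gives
\begin{align*}
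a\,m'(a)\int h^2\nu_a
&\le\int h^2\delta_a\nu_a+2\langle h,(\Delta+a)h\rangle\\
&\le\sqrt a\int\delta_a\nu_a+\frac2a\,\|\sigma_2\|_2^2\,.
\end{align*}
By \eqref{e:mprime},
\begin{equation}\label{e:s2}
m'(a)\int h^2\nu_a\le16\pi\,m'(a)\int\delta_a\nu_a+\frac2{a^2}\|\sigma_2\|_2^2\,.
\end{equation}
Now $(G_a\sigma)^2\le2(G_a\sigma_1)^2+2h^2$ and $\Lambda=32\pi$. By
\eqref{e:s1}, \eqref{e:s2} and \eqref{e:mprime}, the integrand of the
$a$-integral in \eqref{e:err} is at most
\[
\frac1{16\pi}\Bigl(\frac{\|\sigma_1\|_1^2}{6\pi\sqrt a}
+\frac{2\|\sigma_2\|_2^2}{a^2}\Bigr)\,.
\]
Finally, Fubini's theorem gives
\begin{align*}
\int_0^\infty\frac{\|\sigma_1\|_1^2}{\sqrt a}\,da
&=2\iint\sigma(x)\sigma(y)\min\bigl(\sigma(x),\sigma(y)\bigr)^{2/5}dx\,dy\\
&\le2\Bigl(\int\sigma^{6/5}\Bigr)^2\le2\,,\\
\int_0^\infty\frac{\|\sigma_2\|_2^2}{a^2}\,da&=\int\sigma^{6/5}\le1\,,
\end{align*}
and $\frac1{16\pi}\bigl(\frac1{3\pi}+2\bigr)<\frac1{20}$.
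\end{proof}

We introduce the function
\[
\gamma(a)=\frac{a^{3/2}}{12\pi}+\frac{R\sqrt a}{48\pi}\,,
\qquad\text{for which}\quad\gamma'(a)=a\,m'(a)\,.
\]

\begin{prop}\label{p:key}
If $\Delta+V>0$, then
\begin{equation}\label{e:key}
\Ff(V)\le\gamma(a_0)\Vol(M)+\frac1{20}\,.
\end{equation}
If $\sigma=0$, the term $\frac1{20}$ can be omitted.
\end{prop}

\begin{proof}
For $a\ge a_0$ we put
\begin{gather*}
V_a=V+\int_{a_0}^am'(b)\,\nu_b\,db\,,\\
\Phi(a)=\Ff(V_a)+m(a)\int V_a-\gamma(a)\Vol(M)\,.
\end{gather*}
We have $V_a\ge V$, so $\Delta+V_a>0$. By Lemma \ref{l:conc},
\[
\Phi'(a)=m'(a)\Bigl\{\int\bigl(\tilde\rho_{V_a}+m(a)\bigr)\nu_a
+\int(V_a-a)\Bigr\}\,.
\]
We insert \eqref{e:tangent}, which is allowed because $\nu_a\ge0$. By
\eqref{e:nu} the two terms containing $V_a-a$ cancel, and we get
\[
\Phi'(a)\ge m'(a)\int\bigl(\delta_a-\Lambda^{-1}(G_a\sigma)^2\bigr)\nu_a\,.
\]
Lemma \ref{l:err} shows that $\Phi(a_0)\le\Phi(a)+\frac1{20}$. If
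$\sigma=0$, then $\Phi(a_0)\le\Phi(a)$.

Now let $a\to\infty$, with the metric, $V$ and $\sigma$ fixed. The
concavity of $\Ff$ gives
\[
\Phi(a)\le\Bigl\{\Ff(a)+\bigl(a\,m(a)-\gamma(a)\bigr)\Vol(M)\Bigr\}
+\int\bigl(\tilde\rho_a+m(a)\bigr)(V_a-a)\,.
\]
We have $G_a\sigma=O(1/a)$ uniformly, and
$a\,m(a)-\gamma(a)=a^{3/2}/6\pi-R\sqrt a/24\pi$. By Proposition
\ref{p:std}(c), the expression in braces is $O(a^{-1/2})$ and
$\tilde\rho_a+m(a)=O(a^{-3/2})$. By Lemma \ref{l:nu},
$\|V_a-a\|_1=O(a)$. Hence $\limsup_{a\to\infty}\Phi(a)\le0$.

It remains to observe that $m(a_0)\ge0$ and
$\int V=\langle1,(\Delta+V)1\rangle>0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:schr}]
Let $g$ be an arbitrary metric. By the solution of the Yamabe problem
(see \cite{LP}) we can write $g=w^4\hat g$, where $\hat g$ has constant
scalar curvature $R$ and
\[
R\cdot\Vol(M,\hat g)^{2/3}=Y\le6(2\pi^2)^{2/3}\,.
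\]
We apply Proposition \ref{p:key} to $\hat g$. The number
$\beta=\gamma(a_0)\Vol(M,\hat g)$ is given by
\[
\beta=-\frac1{24\pi}\Bigl(\frac{Y_-}6\Bigr)^{3/2}\ \text{ if }Y<0\,,\qquad
\beta=\frac{4K^{3/2}+K^{1/2}}{48\pi}\,Y^{3/2}\ \text{ if }Y>0\,.
\]
In the second case $\beta$ is bounded by an absolute constant. If $Y=0$,
we let $a_0\to0$ and obtain \eqref{e:key} with $\beta=0$.

Theorem \ref{t:schr} now follows from Proposition \ref{p:std}(b) and the
case $\sigma=0$ of Proposition \ref{p:key}.

For Theorem \ref{t:main} we may assume that
$\Vol(M,g)=\int w^6dv_{\hat g}=1$, and we take $\sigma=w^5$. For $\mu>0$
the operator $w^5(\Delta_g+\mu)w^{-1}$ has the form $\Delta_{\hat g}+V$,
and it maps $w$ to $\mu\sigma$. Therefore
$\langle\sigma,G_V\sigma\rangle=1/\mu$, and \eqref{e:key} reads
\[
\detz(\Delta_g+\mu)\cdot\Bigl(1+\frac1{\Lambda\mu}\Bigr)\le e^{\beta+1/20}\,.
\]
As $\mu\to0$, the left side tends to $\Lambda^{-1}\detz\Delta_g$. Since
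$32\pi e^{1/20}<106$, we obtain \eqref{e:main}.
\end{proof}

\section{Computations with Spinors}

In this Section we prove Theorem \ref{t:mass}. We take
$K=\frac14(1-\kappa_0)^{-1}$, where $\kappa_0\in(0,1)$ is the constant
from Proposition \ref{p:div} in the Appendix.

We first make three reductions. Since
$\partial_a\rho_a(x)=-\int G_a(x,y)^2dy$, inequality \eqref{e:mass2} says
that $(\rho_a(x)+m(a))/a$ is a nonincreasing function of $a$. This
function tends to zero at infinity, by Proposition \ref{p:std}(c). Hence
\eqref{e:mass2} implies \eqref{e:mass1}.

Next, replacing $g$ by $ag$, we may assume that $a=1$. Then
\eqref{e:mass2} becomes
\begin{equation}\label{e:goal}
\rho_1(x)+\int G_1(x,y)^2dy\ \ge\ -\frac\kappa{8\pi}\,,
\qquad\text{where}\quad\kappa=1-\frac{R_0}4\ge\kappa_0\,.
\end{equation}

Finally, if $M$ is not orientable, then $G_1(x,y)$ is the sum of the
values of the positive Green function of the orientation cover at the two
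points over $y$. Both terms on the left side of \eqref{e:goal} are then
larger on $M$ than on the cover. So we may assume that $M$ is orientable,
and therefore spin.

Let $\Dd$ be the Dirac operator of a spin structure, and let
$\langle\cdot,\cdot\rangle$ now denote the real part of the Hermitian
product of spinors. By the Lichnerowicz formula,
\[
\Dd^2+\kappa=\nabla^*\nabla+1+\tfrac14(R-R_0)\,,
\]
and this operator is positive. Fix $x$ and a unit spinor $\chi_0$ at $x$.
We define $u$, $\chi$ and $\psi$ by
\[
u=4\pi G_1(x,\cdot)\,,\qquad(\Dd^2+\kappa)\chi=4\pi\delta_x\chi_0\,,
\qquad\psi=\Dd\chi\,.
\]
Kato's inequality shows that the resolvent kernel of $\nabla^*\nabla$
plus a nonnegative potential is dominated by that of $\Delta$ (see
\cite{HSU}). Thus on $M\setminus\{x\}$ we have
\begin{equation}\label{e:kato}
|\chi|\le u\,,\qquad\Dd\chi=\psi\,,\qquad\Dd\psi=-\kappa\chi\,.
\end{equation}
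We also use the vector field $J=\sum_k\langle\chi,e_k\psi\rangle e_k$,
where $e_1,e_2,e_3$ is a local orthonormal frame, acting by Clifford
multiplication.

\begin{lem}\label{l:spin}
On $M\setminus\{x\}$ we have $|J|\le|\chi||\psi|$ and
\begin{equation}\label{e:J}
\dv J=-|\psi|^2-\kappa|\chi|^2\,.
\end{equation}
At the points where $\psi\ne0$,
\begin{equation}\label{e:boch}
|\psi|\dv\nabla|\psi|\ \ge\ |\psi|^2
+\frac12\Bigl|\nabla|\psi|+\frac{\kappa J}{|\psi|}\Bigr|^2\,.
\end{equation}
\end{lem}

\begin{proof}
Clifford multiplication is skew-adjoint, so
$\dv J=-\langle\Dd\chi,\psi\rangle+\langle\chi,\Dd\psi\rangle$. This is
\eqref{e:J}.

The spinor bundle has real rank four. Where $\psi\ne0$, the spinors
$\psi,e_1\psi,e_2\psi,e_3\psi$ form an orthogonal basis, and each has
length $|\psi|$. This gives the bound for $|J|$, and it allows us to
write
\[
\nabla_i\psi=\ell_i\psi+\sum_j\omega_{ij}e_j\psi\,,\qquad
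\ell=\nabla\ln|\psi|\,.
\]
In dimension three, $\sum_{i\ne j}\omega_{ij}e_ie_j$ acts as a vector $v$
whose components are $\pm(\omega_{ij}-\omega_{ji})$, $i<j$. In particular
$|\omega|^2\ge\frac12|v|^2$. Taking the product of $\Dd\psi=-\kappa\chi$
with $e_k\psi$, we find that $|\psi|^2(\ell+v)=-\kappa J$, or
\[
|\psi|\,v=-\nabla|\psi|-\kappa J/|\psi|\,.
\]
Since $\nabla^*\nabla\psi=-(\kappa+R/4)\psi$ and $\kappa+R/4\ge1$, we
have
\[
|\psi|\dv\nabla|\psi|
=|\nabla\psi|^2-\bigl|\nabla|\psi|\bigr|^2+(\kappa+R/4)|\psi|^2
\ge|\psi|^2\bigl(|\omega|^2+1\bigr)\,,
\]
and \eqref{e:boch} follows.
\end{proof}

A rescaling removes $\kappa$ from \eqref{e:boch}. We put
\[
U=\frac u\kappa\,,\qquad A=\frac{|\psi|}{\kappa^2}\,,\qquad
\xi=\frac J{u|\psi|}\,.
\]
Then $|\xi|\le|\chi|/u\le1$ and $AU\xi=J/\kappa^3$. Where $\psi\ne0$,
Lemma \ref{l:spin} gives
\begin{gather*}
\dv\nabla U=U\,,\qquad A\dv\nabla A\ge A^2+\tfrac12|\nabla A+U\xi|^2\,,\\
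-\dv(AU\xi)\ge\kappa A^2+U^2|\xi|^2\ge\kappa_0\bigl(A^2+U^2|\xi|^2\bigr)\,.
\end{gather*}
These are the hypotheses of Proposition \ref{p:div}. Let $r$, $q$ and $Z$
be given by \eqref{e:rq} and \eqref{e:Z}. On $M\setminus\{x\}$ the
function $q$ is locally Lipschitz, while $r$, $q^2$ and $AU\xi$ are
smooth. Hence $Z$ is locally Lipschitz there, also across the zeros of
$\psi$. By unique continuation \cite{Ar}, these zeros have finite order,
so they form a set of measure zero. Thus $\dv Z+U^2\ge0$ almost
everywhere. With $d=d(x,\cdot)$, the divergence theorem gives, for small
$\eta>0$,
\begin{equation}\label{e:flux}
\int U^2\ \ge\ \int_{\{d=\eta\}}Z\cdot\nabla d\,.
\end{equation}

It remains to compute the limit of the right side.

\begin{lem}\label{l:flux}
With $\varrho=4\pi\rho_1(x)$ we have
\[
\lim_{\eta\to0}\int_{\{d=\eta\}}Z\cdot\nabla d
=-\frac{4\pi}{\kappa^2}\Bigl(\varrho+\frac\kappa2\Bigr)\,.
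\]
\end{lem}

\begin{proof}
We write $O_1(d^k)$ for a term of size $O(d^k)$ whose first derivatives
are $O(d^{k-1})$. We use normal coordinates $y$ at $x$ and a frame that
is parallel along the radial geodesics. In this frame $\Dd$ differs from
the Euclidean Dirac operator by $O(d^2)\,\partial+O(d)$. By
\eqref{e:had},
\[
u=d^{-1}+\varrho+O_1(d)\,,\qquad\psi=-d^{-3}\,y\cdot\chi_0+O_1(1)\,.
\]
In particular $|\psi|=d^{-2}+O_1(1)$, with no term of order $d^{-1}$.
From $re^r=1/U$ and $q=Ar^2e^r/(1+r)$ we obtain
\[
r=\kappa d-\kappa(\varrho+\kappa)d^2+O_1(d^3)\,,\qquad
q=1-2(\varrho+\kappa)d+O_1(d^2)\,.
\]
The last term in \eqref{e:Z} is therefore $O(d^{-1})$, and
\[
Z\cdot\nabla d=\frac1{2\kappa^2d^2}
\bigl(-2(\varrho+\kappa)+\kappa\bigr)+O(d^{-1})\,.
\]
The Lemma follows.
\end{proof}

Since $\int U^2=16\pi^2\kappa^{-2}\int G_1(x,y)^2dy$, inequality
\eqref{e:flux} and Lemma \ref{l:flux} give \eqref{e:goal}. This completes
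the proof of Theorem \ref{t:mass}.

\appendix
\section{The Divergence Inequality}

Let $U$ and $A$ be smooth positive functions and let $\xi$ be a smooth
vector field on an open subset of a Riemannian manifold. We define
functions $r>0$, $\e$, $\tau$, $\alpha$, $q$ and $p$ by
\begin{equation}\label{e:rq}
\begin{gathered}
U=\frac{e^{-r}}r\,,\qquad\e=\frac1{1+r}\,,\qquad\tau=1-\e\,,\\
\alpha=\frac{U^2}{2\e}\,,\qquad q=\frac{\tau A}U\,,\qquad p=q-1\,.
\end{gathered}
\end{equation}
For the fields of Section 2 in Euclidean space, $r$ is the distance from
the pole, $q=1$ and $\xi=\nabla r$. Given a constant $\kappa_0$, we put
\[
(c,\ \theta,\ h)=
\begin{cases}
\bigl(\tfrac32,\ 0,\ 0\bigr)&\text{where }q\le1\,,\\[2pt]
\bigl(1,\ \kappa_0,\ 2(q-1-\ln q)\bigr)&\text{where }q>1\,,
\end{cases}
\]
and
\begin{equation}\label{e:Z}
Z=\alpha\Bigl\{q\nabla q+\frac{\e(q^2+1)}2\nabla r\Bigr\}
-\alpha\,\frac{cp^2}r\,\nabla r-\frac{\kappa_0}4\,hAU\xi\,.
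\end{equation}
Both $cp^2$ and $h$ are $C^1$ functions of $q$.

\begin{prop}\label{p:div}
There is an absolute constant $\kappa_0\in(0,1)$ such that the conditions
$|\xi|\le1$ and
\begin{align}
\dv\nabla U&=U\,,\label{e:h1}\\
A\dv\nabla A&\ge A^2+\tfrac12|\nabla A+U\xi|^2\,,\label{e:h2}\\
-\dv(AU\xi)&\ge\kappa_0\bigl(A^2+U^2|\xi|^2\bigr)\label{e:h3}
\end{align}
imply that $\dv Z+U^2\ge0$.
\end{prop}

We denote the three terms in \eqref{e:Z}, with their signs, by $Z_1$,
$Z_2$ and $Z_3$. We use the vector fields
\begin{gather*}
P=\nabla r\,,\qquad Q=\nabla q\,,\qquad S=qP-\xi\,,\\
W=pP\,,\qquad X=p\,\xi\,,\qquad T=W+X\,.
\end{gather*}

\begin{lem}\label{l:three}
Under the hypotheses \eqref{e:h1}--\eqref{e:h3} and $|\xi|\le1$,
\begin{align}
\frac{\dv Z_1+U^2}\alpha&\ge|Q|^2+\tfrac12|Q-\tau S|^2\notag\\
&\quad+\e\bigl\{|S|^2+(1+\e)\bigl(S\cdot T-\tfrac12|T|^2\bigr)\bigr\}\label{e:Z1}\\
&\quad+\e(1-|\xi|^2)\bigl\{1-(1+\e)\bigl(p+\tfrac12p^2\bigr)\bigr\}\,,\notag\\
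\frac{\dv Z_2}\alpha&=c\,\e\Bigl\{\frac{|W|^2}{\tau^2}
-\frac{2W\cdot Q}\tau+p^2\Bigr\}\,,\label{e:Z2}\\
\frac{\dv Z_3}\alpha&\ge\e\Bigl\{\frac{\theta^2}2\Bigl(\frac{p^2}{\tau^2}
+|X|^2\Bigr)-\frac{\theta X\cdot Q}\tau\Bigr\}\,.\label{e:Z3}
\end{align}
\end{lem}

\begin{proof}
Put $N=\tau+2/r$. With a prime denoting $d/dr$, we have
\begin{gather*}
U'=-U/\tau\,,\qquad(U/\tau)'=-NU/\tau\,,\qquad\alpha'=-(N+1)\alpha\,,
\qquad\e'=-\e^2\,,\\
N\tau=1+\e^2=\tau^2+2\e\,,\qquad
N'+\tfrac12N^2=\tfrac12\tau^2+2\e+\e^2\,.
\end{gather*}
Equation \eqref{e:h1} becomes $\dv P=N|P|^2-\tau$, and therefore
\begin{equation}\label{e:P}
\alpha^{-1}\dv(\alpha P)=-|P|^2-\tau\,.
\end{equation}
Since $A=qU/\tau$, we have $(\tau/U)\nabla A=Q-NqP$ and
\[
(\tau/U)\dv\nabla A=\dv Q-2NP\cdot Q+q\bigl(N\tau-N'|P|^2\bigr)\,.
\]
Hence \eqref{e:h2} becomes
\begin{align*}
q\dv Q&\ge2Nq\,P\cdot Q+q^2\bigl(N'|P|^2-\e^2\bigr)
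+\tfrac12|Q-NqP+\tau\xi|^2\\
&=(N+\tau)q\,P\cdot Q+\tfrac12|Q-\tau S|^2\\
&\qquad+\e\bigl\{q^2\bigl((2+\e)|P|^2-\e\bigr)-2q\,\xi\cdot P\bigr\}\,.
\end{align*}
On the other hand, by \eqref{e:P},
\begin{align*}
\alpha^{-1}\dv Z_1&=|Q|^2+q\dv Q-(N+\tau)q\,P\cdot Q\\
&\qquad-\tfrac12\e(q^2+1)\bigl((1+\e)|P|^2+\tau\bigr)\,.
\end{align*}
We combine these two formulas and add $U^2/\alpha=2\e$. The result is
\begin{multline*}
\frac{\dv Z_1+U^2}\alpha\ge|Q|^2+\tfrac12|Q-\tau S|^2\\
+\e\bigl\{|S|^2+1-|\xi|^2+\tfrac12(1+\e)(q^2-1)(|P|^2-1)\bigr\}\,.
\end{multline*}
We have $T=(q-1)(P+\xi)$ and $2S-T=(q+1)(P-\xi)$, so that
\[
(q^2-1)(|P|^2-1)=T\cdot(2S-T)-(2p+p^2)(1-|\xi|^2)\,.
\]
This proves \eqref{e:Z1}.

Formula \eqref{e:Z2} follows from \eqref{e:P}, because $1/r=\e/\tau$ and
$1/r+1/r^2=\e/\tau^2$.

Both sides of \eqref{e:Z3} vanish where $q\le1$. Where $q>1$ we have
$q\,dh/dq=2p$, and \eqref{e:h3} gives
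\[
\frac{\dv Z_3}\alpha\ge\frac{\kappa_0\e}2
\Bigl\{\kappa_0h\Bigl(\frac{q^2}{\tau^2}+|\xi|^2\Bigr)
-\frac{2X\cdot Q}\tau\Bigr\}\,.
\]
For $q\ge1$ we have $h-p^2/q=q-q^{-1}-2\ln q\ge0$, and the function
$q/\tau^2+|\xi|^2/q$ is increasing in $q$. Thus
$h\,(q^2/\tau^2+|\xi|^2)\ge p^2/\tau^2+|X|^2$, which proves \eqref{e:Z3}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:div}]
We assume that $1/\sqrt2\le\kappa_0\le1$ and put
\[
\Omega=\tfrac13(2cW+\theta X)\,,\qquad
E=c|W|^2+\tfrac12\theta^2|X|^2-\tfrac32|\Omega|^2\,.
\]
Then $E=0$ where $q\le1$, and $E=\frac13|W-\kappa_0X|^2$ where $q>1$. We
add the three formulas of Lemma \ref{l:three}, using
$p^2=|X|^2+(1-|\xi|^2)p^2$ in \eqref{e:Z2} and \eqref{e:Z3}. This gives
\begin{equation}\label{e:sum}
\begin{aligned}
\frac{\dv Z+U^2}\alpha
&\ge\tfrac32|Q|^2-Q\cdot\Bigl(\tau S+\frac{3\e}\tau\Omega\Bigr)
+\tfrac12\tau^2|S|^2\\
&\quad+\e\Bigl\{|S|^2+\frac{3|\Omega|^2}{2\tau^2}+\frac E{\tau^2}
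+\bigl(c+\tfrac12\theta^2\bigr)|X|^2\Bigr\}\\
&\quad+\e(1+\e)\bigl(S\cdot T-\tfrac12|T|^2\bigr)+\e(1-|\xi|^2)\,b\,,
\end{aligned}
\end{equation}
where
\[
b=1-(1+\e)p+\Bigl(c-\frac{1+\e}2+\frac{\theta^2}{2\tau^2}\Bigr)p^2\,.
\]
If $p\le0$, then clearly $b\ge1$. If $p>0$, then $\theta^2\ge\frac12$ and
$1/\tau\ge1+\e$ give $b\ge\bigl(1-\frac12(1+\e)p\bigr)^2$. So the last
term in \eqref{e:sum} may be dropped.

The minimum over $Q$ of the first line on the right side of \eqref{e:sum}
is
\[
\tfrac13\tau^2|S|^2-\e\,S\cdot\Omega-\frac{3\e^2}{2\tau^2}|\Omega|^2\,.
\]
We drop its first term. The terms in $|\Omega|^2$ then add up to
$3\e|\Omega|^2/2\tau$. Since $1/\tau=1+\e+\e^2/\tau$, we have
\[
\frac{3|\Omega|^2}{2\tau}\ge\tfrac32(1+\e)|\Omega|^2
-2\e\,S\cdot\Omega-\tfrac23\tau|S|^2\,.
\]
Using also $E/\tau^2\ge E$, we arrive at $\dv Z+U^2\ge\alpha\e H_\e$,
where
\begin{align*}
H_\e&=(1+2\e)\bigl(\tfrac13|S|^2-S\cdot\Omega\bigr)
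+(1+\e)\bigl(\tfrac32|\Omega|^2+S\cdot T-\tfrac12|T|^2\bigr)\\
&\qquad+\bigl(c+\tfrac12\theta^2\bigr)|X|^2+E\,.
\end{align*}
This is a quadratic form in $(S,W,X)$ whose coefficients are affine
functions of $\e\in[0,1]$. It is therefore enough to examine $\e=0$ and
$\e=1$.

Suppose that $q\le1$. Then $\Omega=W$, and
\begin{align*}
H_0&=\tfrac13\bigl|S+\tfrac32X\bigr|^2+\bigl|W-\tfrac12X\bigr|^2\,,\\
H_1&=\bigl|S+\tfrac12X\bigr|^2+\bigl|W-\tfrac12X\bigr|^2+(X-W)\cdot(S-W)\,.
\end{align*}
Both are nonnegative, because $(X-W)\cdot(S-W)=-p\,|P-\xi|^2\ge0$.

Suppose that $q>1$. For $\kappa_0=1$ we have
\begin{align*}
H_0&=\tfrac13\bigl|S+\tfrac12W+X\bigr|^2
+\tfrac5{12}\bigl|W-\tfrac85X\bigr|^2+\tfrac1{10}|X|^2\,,\\
H_1&=\bigl|S+\tfrac12X\bigr|^2+\tfrac23|W-X|^2+\tfrac14|X|^2\,.
\end{align*}
These two forms are positive definite. For general $\kappa_0$ they are
given by $3\times3$ matrices which depend only on $\kappa_0$, and do so
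continuously. We fix $\kappa_0<1$ so close to $1$ that both matrices
remain positive definite. Then $H_\e\ge0$ in all cases, and the
Proposition is proved.
\end{proof}

\end{document}
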